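\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\eps{\varepsilon}
\def\C{{\mathcal C}}
\def\H{{\mathcal H}}
\def\B{{\mathcal B}}
\def\R{{\mathcal R}}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Stability of homoclinic classes and SRB measures]{Stability of homoclinic classes and SRB measures for surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $C^r$ diffeomorphisms of closed surfaces, $1<r\le\infty$. Buzzi, Crovisier and Sarig have shown that such a map has finitely many homoclinic classes of entropy at least $t$ whenever $t$ exceeds its minimal dilation divided by $r$. We show that small perturbations create no new ones: each class of a nearby map with entropy at least $t$ is the continuation of one of these. We prove a corresponding statement for SRB measures. This settles three conjectures of Buzzi, Luo and Yang. Moreover, each of these classes carries a measure of maximal entropy, which varies continuously in the weak$^*$ topology as long as classes do not merge.
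\end{abstract}

\maketitle

\section{Introduction}

The recurrent dynamics of an Axiom A diffeomorphism without cycles splits into finitely many pieces, and every nearby map has the same pieces. Without uniform hyperbolicity there may be infinitely many pieces, and arbitrarily small perturbations may create more. In this paper we ask whether, on a surface, a piece with a definite amount of entropy can be created in this way. We ask the same of Sinai--Ruelle--Bowen (SRB) measures, which describe the statistics of a set of orbits of positive area.

Let $f$ be a $C^r$ diffeomorphism of a closed surface $M$, where $r>1$ is real or infinite. For an ergodic invariant probability measure $\nu$ we denote its entropy by $h(\nu)$ and its Lyapunov exponents by $\lambda^-(\nu)\le\lambda^+(\nu)$. If $h(\nu)>0$, then Ruelle's inequality gives
\[
\lambda^-(\nu)\le -h(\nu)<0<h(\nu)\le\lambda^+(\nu).
\]
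By an \emph{SRB measure} we mean an ergodic measure with $h(\nu)=\lambda^+(\nu)>0$. By \cite{LY} this agrees with the usual definition in terms of conditional measures on unstable manifolds.

The pieces we consider were introduced in \cite{BCS1}. Two ergodic measures with $\lambda^-<0<\lambda^+$ are \emph{homoclinically related} if the unstable manifolds of a positive measure set for each of them meet transversally the stable manifolds of a positive measure set for the other. This is an equivalence relation, and its classes are the \emph{homoclinic classes}. Each class $\C$ contains the measure on some periodic orbit. Its entropy is $h(\C):=\sup_{\nu\in\C}h(\nu)$. The relevant entropy thresholds involve the dilations
\[
\lambda^u(f):=\lim_{k\to\infty}\frac1k\log\|Df^k\|_\infty,\qquad
\lambda_{\min}(f):=\min\{\lambda^u(f),\lambda^u(f^{-1})\},
\]
which are upper semicontinuous in the $C^1$ topology. Quotients by $r=\infty$ are understood to be zero.

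Buzzi, Crovisier and Sarig \cite{BCS1} proved that only finitely many classes have entropy above any given level larger than $\lambda_{\min}(f)/r$. For $r=\infty$ they also showed that the number of ergodic measures of maximal entropy is upper semicontinuous at maps of positive entropy. Burguet \cite{Bur} proved that a measure of maximal entropy exists when $h_{top}(f)>\lambda_{\min}(f)/r$. Under the same condition, Buzzi, Luo and Yang \cite{BLY} extended the semicontinuity to finite $r$. These perturbation results concern the classes at the top of the entropy spectrum.

In \cite[\S1.2]{BLY} three conjectures are made about what happens below the top. The first is that the number of classes with entropy at least $t>\lambda_{\min}(f)/r$ is upper semicontinuous. The second is that, when this number does not drop, the classes of the perturbed map are continuations of those of $f$. The third is that, for $C^\infty$ maps, the number of SRB measures with entropy above a given positive level is upper semicontinuous. We prove all three.

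Our approach has some resemblance to the work of Freitas and Todd \cite{FT} on equilibrium states of interval maps for the potentials $-s\log|Df|$. They pass to inducing schemes, match the branches of bounded inducing time with those of the limit map, and control the remaining branches uniformly. Gibbs estimates then carry information between the limit map and its neighbours, and a uniqueness theorem identifies the limit measure. Their uniform control comes from growth conditions along the critical orbits. We assume no growth condition. Instead we induce on unstable arcs, and show that smoothness alone bounds the free energy of the long branches.

\subsection{Statement of results}

We write $f_n\to f$ if $f$ and the $f_n$ are $C^r$ diffeomorphisms, $f_n$ converges to $f$ in the $C^1$ topology, and $\sup_n\|f_n\|_{C^r}<\infty$. For $r=\infty$ the bound is required for each finite order. This holds if $f_n$ converges to $f$ in the $C^r$ topology, and it implies $f_n^{-1}\to f^{-1}$.

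In each homoclinic class $\C$ of $f$ fix a periodic orbit $O_\C$. If $g$ is $C^1$-close to $f$, the \emph{continuation} $\C_g$ is the class of $g$ containing the hyperbolic continuation of $O_\C$. Transverse intersections persist, so another choice of orbit gives the same class once $g$ is close enough to $f$. Let $\H(f,t)$ be the set of classes of $f$ with $h(\C)\ge t$.

\begin{maintheorem}\label{thm:classes}
Let $f_n\to f$ and $t>\lambda_{\min}(f)/r$. For all large $n$, every class in $\H(f_n,t)$ is the continuation of a class in $\H(f,t)$. In particular,
\[
\#\H(f_n,t)\le\#\H(f,t)<\infty.
\]
\end{maintheorem}

This contains the first two conjectures, and shows that the hypothesis on the number of classes in the second one is not needed. The next theorem gives the third, and also covers finite smoothness. Let $N(f,b)$ be the number of SRB measures of $f$ with entropy at least $b$.

\begin{maintheorem}\label{thm:SRB}
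Let $f_n\to f$ and $b>\lambda^u(f)/r$.
\begin{itemize}
\item[(a)] For all large $n$, every SRB measure of $f_n$ with entropy at least $b$ lies in the continuation of a class of $f$ which contains an SRB measure with entropy at least $b$. In particular,
\[
N(f_n,b)\le N(f,b)<\infty.
\]
\item[(b)] Suppose that $f$ has no SRB measure with entropy larger than $b$, and that $\nu_n$ are SRB measures for $f_n$ with $h(\nu_n)\to b$. Then every weak$^*$ limit point of $(\nu_n)_n$ is a convex combination of SRB measures of $f$ with entropy $b$.
\end{itemize}
\end{maintheorem}

In particular $N(\cdot,b)$ is bounded on every $C^\infty$-compact set of diffeomorphisms, for every $b>0$. In \cite{BLY} local boundedness is also listed as unknown. The entropy bound defining $N(f,b)$ must be non-strict, see Remark~\ref{rmk:sharp}. It was shown in \cite{BCS2} that, in the $C^\infty$ case, limits of SRB measures with entropy bounded below have an SRB component. Counting the measures requires in addition that we locate them in homoclinic classes.

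We also obtain statistical stability class by class.

\begin{maintheorem}\label{thm:MME}
Every class $\C$ of $f$ with $h(\C)>\lambda_{\min}(f)/r$ contains a unique measure $\mu_\C$ with entropy $h(\C)$. Let $f_n\to f$, and suppose that for each other class $\C'$ with $h(\C')\ge h(\C)$ we have $\C'_{f_n}\ne\C_{f_n}$ for all large $n$. Then $h(\C_{f_n})\to h(\C)$, and $\mu_{\C_{f_n}}\to\mu_\C$ in the weak$^*$ topology.
\end{maintheorem}

Uniqueness here is due to \cite{BCS1}. Existence was known for $r=\infty$, see \cite{BCS3}, and for the classes of largest entropy \cite{Bur}.

The three theorems follow from one inequality for the free energy $h-s\lambda^+$. Let $f_n\to f$, and let $\nu_n$ be ergodic measures for $f_n$ with positive entropy, converging in the weak$^*$ topology to $\mu$. We say that a class $\C$ of $f$ is \emph{matched} with $(\nu_n)_n$ if $\nu_n\in\C_{f_n}$ for infinitely many $n$. Let $\mu_x$ be the ergodic component of $\mu$ at $x$, and put $h_x:=h(\mu_x)$ and $\lambda_x:=\lambda^+(\mu_x)$. Let $X$ be the set of points $x$ such that $h_x>0$ and the class of $\mu_x$ is matched.

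\begin{proposition}\label{prop:main}
In this setting, for every $s\in[0,1)$ and every $\kappa>(1-s)\lambda^u(f)/r$,
\[
\limsup_{n\to\infty}\big(h(\nu_n)-s\lambda^+(\nu_n)\big)\le
\kappa+\int_X(h_x-s\lambda_x-\kappa)^+\,d\mu(x).
\]
\end{proposition}

Related bounds, in which part of the limit measure is discarded, were proved for interval maps by Dobbs and Todd \cite{DT} and for surfaces in \cite{BCS2,Bur}. The surface results do not say which homoclinic classes carry the part that is kept.

\subsection{Structure of the paper}

In Section~\ref{sec:classes} we show that, near an unmatched class, the measures $\nu_n$ live on sets of small diameter. This adapts the quadrilateral argument of \cite{BCS1}, in the asymmetric form found in \cite{BLY}. In Section~\ref{sec:inducing} we build inducing schemes on unstable arcs and count their branches. The inducing times are a variant of Burguet's geometric times \cite{Bur,BurSRB}, and the long branches play the role of the neutral blocks of \cite{BCS2}. In Section~\ref{sec:blocks} we describe typical orbit blocks of the limit measure. Proposition~\ref{prop:main} is proved in Section~\ref{sec:bound}, and the theorems in Section~\ref{sec:proofs}.

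The main new step is to combine these descriptions, so that each stretch of an orbit is paid for once: either by the smoothness of the map or by an ergodic component of the limit. Adding the two costs would give a worse threshold. Keeping the parameter $s$ allows us to reach SRB measures by letting $s\to1$.

All the inequalities involving $r$ in the hypotheses are strict, so the case $r=\infty$ follows by taking a large finite $r$. From now on $r<\infty$.

\section{Matching of homoclinic classes}\label{sec:classes}

We use the following known facts about a $C^r$ diffeomorphism $g$ of $M$. Here $\C$ is a homoclinic class of $g$ and $O$ is a periodic orbit in $\C$.

\begin{itemize}
\item[(H1)] For every $0<t<h(\C)$ there is a horseshoe with entropy larger than $t$ all of whose ergodic measures belong to $\C$; see \cite{Kat} and \cite[\S2]{BCS1}. Since horseshoes persist, $\liminf_n h(\C_{g_n})\ge h(\C)$ whenever $g_n\to g$.

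\item[(H2)] For $p\in O$ let $H(p)$ be the closure of the set of transverse intersections of $W^s(p)$ with $W^u(p)$. We call these sets the \emph{pieces} of $\C$. They are permuted by $g$, and their union carries every measure in $\C$; see \cite[\S2, \S5]{BCS1}.

\item[(H3)] If $\nu\in\C$ has positive entropy, then $\nu$-almost every point lies in the interior of arbitrarily small \emph{quadrilaterals} for $O$. These are discs bounded by two arcs of $W^s(O)$ and two arcs of $W^u(O)$, transverse at the corners; see \cite[\S2]{BCS1}.

\item[(H4)] If $\nu$ is ergodic and $h(\nu)>0$, its conditional measures on unstable manifolds have dimension $h(\nu)/\lambda^+(\nu)$; see \cite{LY}, and \cite{Bro} for $r<2$. So every set of positive $\nu$-measure meets arbitrarily short unstable arcs in sets of at least this Hausdorff dimension.

\item[(H5)] Let $\Lambda$ be a horseshoe, $W$ one of its local unstable manifolds and $\Gamma$ a $C^r$ arc. The set of $z\in\Lambda\cap W$ such that $W^s_{loc}(z)$ is somewhere tangent to $\Gamma$ has Hausdorff dimension at most $1/r$. This is the dynamical Sard theorem of \cite[\S4]{BCS1}.

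\item[(H6)] The class $\C$ contains at most one measure with entropy $h(\C)$ \cite[Corollary 3.3]{BCS1}, and at most one SRB measure \cite{RRTU}.
\end{itemize}

We call two arcs \emph{transverse} if they have no point of tangency, so disjoint arcs are transverse. For compact arcs this is a $C^1$-open condition.

\begin{lemma}\label{lem:sard}
Suppose that $h(\C)>\lambda^u(g)/r$, and let $\Gamma$ be a finite union of compact $C^r$ arcs. Then every compact arc of $W^s(O)$ is a $C^1$ limit of arcs of $W^s(O)$ which are transverse to $\Gamma$.
\end{lemma}

\begin{proof}
By (H1) choose a horseshoe $\Lambda$ related to $O$, with entropy larger than $\lambda^u(g)/r$. Applying (H4) to its measure of maximal entropy, we find a local unstable manifold which meets $\Lambda$ in a set of dimension larger than $1/r$. Applying (H5) to the countably many arcs in the iterates of $\Gamma$, we find $z\in\Lambda$ such that $g^{-k}(W^s_{loc}(z))$ is transverse to $\Gamma$ for every $k\ge0$.

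Since $O$ and $\Lambda$ are homoclinically related, the inclination lemma shows that the given arc is a $C^1$ limit of arcs contained in the sets $g^{-k}(W^s_{loc}(z))$. For the same reason, each of these arcs is a $C^1$ limit of arcs of $W^s(O)$. Openness of transversality completes the proof.
\end{proof}

\begin{lemma}\label{lem:small}
Let $f_n\to f$, let $\C$ be a class of $f$ with $h(\C)>\lambda^u(f)/r$, and let $y$ lie in the interior of arbitrarily small quadrilaterals for $O_\C$. For every $\delta>0$ there is an open set $U\ni y$ with the following property for all large $n$. If $\C'\ne\C_{f_n}$ is a class of $f_n$ with $h(\C')>\lambda^u(f_n)/r$, then every piece of $\C'$ which meets $U$ has diameter at most $\delta$.
\end{lemma}

\begin{proof}
Take a quadrilateral around $y$ inside $B(y,\delta/3)$, and prolong its sides slightly past the corners. There is an open set $U\ni y$ such that any four arcs which are $C^1$-close to these sides separate $U$ from $M\setminus B(y,\delta/2)$. For large $n$ the stable and unstable manifolds of the continuation $O_n$ of $O_\C$ contain such arcs. Also $h(\C_{f_n})>\lambda^u(f_n)/r$ by (H1).

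Suppose that a piece $H(p)$ of $\C'$ meets $U$ and has diameter larger than $\delta$. Then $W^s(p)\cap W^u(p)$ contains a point of $U$ and a point outside the closure of $B(y,\delta/2)$. These two points are joined by compact arcs $\Gamma^u\subset W^u(p)$ and $\Gamma^s\subset W^s(p)$. Let $O'$ be the orbit of $p$. As $O'\ne O_n$, the stable manifolds of the two orbits are disjoint, and so are their unstable manifolds.

By Lemma~\ref{lem:sard} for $O_n$, we may choose the two stable sides transverse to $\Gamma^u$. The arc $\Gamma^u$ meets one of the four sides, and this cannot be an unstable side. So $W^u(O')$ has a transverse intersection with $W^s(O_n)$.

By Lemma~\ref{lem:sard} for $O'$, we may replace $\Gamma^s$ by a nearby arc of $W^s(O')$ which is transverse to the two unstable sides. This arc also meets one of the four sides, and this cannot be a stable side. So $W^s(O')$ has a transverse intersection with $W^u(O_n)$. Hence $\C'=\C_{f_n}$, a contradiction.
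\end{proof}

\section{Inducing schemes on unstable arcs}\label{sec:inducing}

In this section $K$ denotes constants which depend only on $r$. The \emph{speed} of a $C^r$ curve $\sigma:[-1,1]\to M$ is $\|D\sigma\|_\infty$. Following \cite{Bur}, the curve is \emph{bounded} if its derivatives of orders $2,\dots,\lfloor r\rfloor$ have norm at most one sixth of its speed. When $r$ is not an integer, the same bound is required of the $(r-\lfloor r\rfloor)$-H\"older seminorm of the top derivative. We only consider curves of small speed, and these norms are taken in exponential charts.

On a bounded curve $D\sigma$ oscillates by at most a third of the speed. Hence $\|D\sigma(u)\|$ is everywhere comparable with the speed, and arc length is comparable with distance in $M$. Moreover, the restriction to a subinterval of relative length at most $1/K$ is again bounded, after affine reparametrisation.

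We use Burguet's form of Yomdin's reparametrisation lemma \cite[Lemma 12]{Bur}. For non-integer $r$ see \cite[\S1.1]{BLY} and \cite{LuY}.

\begin{lemma}\label{lem:rep}
Given a bound on the $C^r$ norms of $g$ and $g^{-1}$, there is $\eps>0$ such that the following holds for every bounded curve $\sigma$ of speed at most $\eps$ and all integers $\alpha,\beta$. The set of $u\in[-1,1]$ with
\[
\big\lceil\log\|Dg(\sigma(u))\|\big\rceil=\alpha,\qquad
\big\lceil\log\|Dg|_{T_{\sigma(u)}\sigma}\|\big\rceil=\beta
\]
is covered by at most $Ke^{(\alpha-\beta)/(r-1)}$ subintervals, on each of which $g\circ\sigma$ is bounded after affine reparametrisation.
\end{lemma}

Fix such $g$, $\eps$ and $\sigma$. In the application $g$ will be a $q$th iterate, and we assume that $\|Dg\|_\infty\le e^{q\lambda}$ for some $\lambda>0$. For an interval $J\subset[-1,1]$, let $\sigma_{j,J}$ be the curve $g^j\circ\sigma|_J$, affinely reparametrised by $[-1,1]$, and let $|J|_j$ be its length. We say that $J$ is \emph{$j$-admissible} if $\sigma_{j,J}$ is bounded and has speed at most $\eps$. The \emph{label} of $u$ at time $j$ is the pair $(\alpha_j,\beta_j)$ defined as in Lemma~\ref{lem:rep} for the curve $g^j\circ\sigma$ at $u$. For a set $E$ of times we put
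\[
S(E):=\sum_{j\in E}\beta_j .
\]

We now assign to each $u\in[-1,1]$ a set of \emph{return times} and, for each $j\ge0$, a $j$-admissible interval $J_j(u)\ni u$. Time $0$ is a return time, and $J_0(u)=[-1,1]$. Suppose that the intervals $J_{j-1}(u)$ are defined, and that there are finitely many of them. For each such interval $J$ and each label, fix a cover as in Lemma~\ref{lem:rep} for the curve $\sigma_{j-1,J}$. Given $u$, choose an interval $J'\ni u$ from the cover associated with $J_{j-1}(u)$ and with the label of $u$ at time $j-1$.

If the speed $v$ of $\sigma_{j,J'}$ is at most $\eps$, put $J_j(u):=J'$. Otherwise $j$ is a return time for $u$. In that case we cut $J'$ into $\lceil Kv/\eps\rceil$ equal intervals, which we call \emph{candidates}. Each candidate $J''$ is $j$-admissible, and $|J''|_j$ is comparable with $\eps$. From all the candidates at time $j$, select a subfamily $\R_j$ which has the same union and covers no point more than twice. If $j$ is a return time for $u$, let $J_j(u)$ be an element of $\R_j$ containing $u$.

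Because of the bounded overlap, for $j\ge1$ and $T\ge1$,
\begin{equation}\label{eq:overlap}
\text{an interval $J$ with $|J|_j\le T\eps$ meets at most $KT$ elements of $\R_j$.}
\end{equation}
If $i<j$ are consecutive return times of $u$, we call $[i,j)$ an \emph{excursion} of $u$. The excursions correspond to the branches of our inducing scheme, which we now count.

\begin{lemma}\label{lem:count}
Let $i<j$ and $k=j-i$. Let $A$ be a set of points which have a return at time $i$ and none in $(i,j)$. Suppose that they share the same interval $J_i(u)$, and the same labels on $[i,j)$. Put $S=S([i,j))$. If $j$ is a return time for all $u\in A$, then the number of intervals $J_j(u)$, $u\in A$, is at most
\begin{itemize}
\item[(a)] $Ke^{S}$;
\item[(b)] $K^ke^{q\lambda}e^{(kq\lambda-S)/(r-1)}$;
\item[(c)] $K$, provided that $\diam g^i(\sigma(A))\le\eps e^{-kq\lambda}$.
\end{itemize}
If $j$ is a return time for no $u\in A$, then the bound {\rm(b)} still holds.
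\end{lemma}

\begin{proof}
Let $J$ be the common interval $J_i(u)$. All the intervals chosen for $u\in A$ during the next $k$ steps, up to and including the candidate $J''\ni u$ at time $j$, are contained in $J$.

(a) Both $g^i\circ\sigma$ and $g^j\circ\sigma$ have bounded distortion on $J''$. The derivative of $g^k$ along the curve at $g^i(\sigma(u))$ is at most $e^S$. This gives the Gibbs estimate
\[
|J''|_i\ge K^{-1}\eps e^{-S}.
\]
Choose among these candidates a cover of $A$ with overlap at most two. Since $|J|_i\le2\eps$, it has at most $Ke^S$ elements. Now apply \eqref{eq:overlap} to each of them.

(b) Each $\alpha$ is at most $q\lambda+1$. So $k$ applications of Lemma~\ref{lem:rep} produce at most $K^ke^{(kq\lambda-S)/(r-1)}$ intervals $J'$ at time $j$. If there is no return, these are the intervals $J_j(u)$. Otherwise we use $|J'|_j\le2e^{q\lambda}\eps$ and \eqref{eq:overlap}.

(c) Since $\sigma_{i,J}$ is bounded, the smallest interval $J^*$ containing $A$ has $|J^*|_i\le K\eps e^{-kq\lambda}$. Hence $|J^*|_j\le K\eps$, and \eqref{eq:overlap} applies.
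\end{proof}

Using (a) when $S\le kq\lambda/r$ and (b) when $S\ge kq\lambda/r$, we see that for each $s\in[0,1]$ the logarithm of the number of intervals is at most
\begin{equation}\label{eq:tail}
sS+(1-s)\frac{kq\lambda}{r}+q\lambda+k\log K .
\end{equation}
If $j$ is not a return time, this remains true provided that $S\ge kq\lambda/r$. This is our uniform estimate on the long branches. The balance between (a) and (b) is also the source of the threshold in \cite{Bur}.

\section{Orbit blocks of the weak$^*$ limit}\label{sec:blocks}

In this section and the next we fix the data of Proposition~\ref{prop:main}, and denote the right hand side of its inequality by $P$. Passing to a subsequence can only shrink $X$. We may therefore assume that $h(\nu_n)-s\lambda^+(\nu_n)$ converges, and that it exceeds $\kappa$ for all $n$.

Choose $D$ with $\|Df^{\pm1}\|_\infty<e^{D-2}$, and $\lambda\in(\lambda^u(f),D)$ with $(1-s)\lambda/r<\kappa$. Ruelle's inequality gives $(1-s)h(\nu_n)>\kappa$. Hence, for large $n$,
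\begin{equation}\label{eq:thick}
\lambda^+(\nu_n)\ge h(\nu_n)>\lambda/r>\lambda^u(f_n)/r .
\end{equation}

Let $\hat M$ be the bundle of tangent lines to $M$, with points $\hat x=(x,E)$. We regard functions and sets on $M$ as functions and sets on $\hat M$. Let $\hat\nu_n$ be the lift of $\nu_n$ to the unstable direction. We may assume that $\hat\nu_n\to\hat\mu$. Then $\hat\mu$ projects to $\mu$ and is invariant under the map induced by $Df$. The continuous functions
\[
\chi_k(\hat x):=\frac1k\log\|Df^k|_E\|
\]
converge $\hat\mu$-almost everywhere to a limit $\chi(\hat x)$, which is one of the two Lyapunov exponents of $\mu_x$.

Fix a small $\gamma>0$ such that $1/\gamma$ is an integer. By Lusin's theorem there are a continuous function $\Phi:M\to[\kappa,\kappa+D]$ and a set $A_0$ with $\mu(A_0)>1-\gamma$ such that
\[
\Phi(x)=\kappa+{\bf 1}_X(x)\,(h_x-s\lambda_x-\kappa)^+\quad\text{for }x\in A_0 .
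\]
In particular $\int\Phi\,d\mu\le P+D\gamma$. Below, $c$ ranges over the multiples of $\gamma$ in $[0,D]$. A \emph{Bowen ball} is a set of the form
\[
\{x: d(f^jx,f^jy)<\eta\text{ for }0\le j<k\}.
\]

\begin{lemma}\label{lem:blocks}
Let $\eta>0$. For every large $k$ there are an open set $U\subset M$, and families $\B_c$ of at most $e^{k(c+\gamma)}$ Bowen balls, with the following properties.
\begin{itemize}
\item[(i)] For all large $n$, if a piece $H$ of the class of $\nu_n$ meets $U$, then $\diam f_n^j(H)\le\eta$ for $0\le j\le k$.
\item[(ii)] We have $\hat\mu(A_0\setminus G)<\gamma^2$, where $G\subset\hat M$ is the open set of points $\hat x$ which satisfy at least one of:
\begin{itemize}
\item[(N)] $\chi_k(\hat x)<\gamma$;
\item[(U)] $x\in U$ and $\chi_k(\hat x)>0$;
\item[(B$_c$)] $x$ lies in a ball of $\B_c$ and $c-s\chi_k(\hat x)<\Phi(x)+2\gamma$, for some $c$.
\end{itemize}
\end{itemize}
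\end{lemma}

\begin{proof}
Take a finite partition $\mathcal Q$ of $M$ into sets of diameter less than $\eta$, and put $\mathcal Q_k=\bigvee_{j<k}f^{-j}\mathcal Q$. Each atom of $\mathcal Q_k$ lies in a Bowen ball. Let $\B_c$ consist of one such ball for each atom of $\mu$-measure at least $e^{-k(c+\gamma)}$. By the Shannon--McMillan--Breiman theorem, $-\frac1k\log\mu(\mathcal Q_k(x))$ converges almost everywhere to a limit which is at most $h_x$.

Consequently, for all large $k$, the following holds outside a set of $\hat\mu$-measure less than $\gamma^2/2$. The point $x$ lies in a ball of $\B_c$ for every $c\ge h_x$. Moreover $|\chi_k-\chi|<\gamma$, and $\chi_k>0$ if $\chi>0$. Fix such a $k$.

Let $Y$ be the set of $x\notin X$ with $h_x>0$ and $h_x-s\lambda_x>\kappa$. For $x\in Y$, Ruelle's inequality gives $h_x>\lambda^u(f)/r$. The class $\C$ of $\mu_x$ is not matched, so $\nu_n\notin\C_{f_n}$ for large $n$. Put $\delta=\eta e^{-Dk}$. By (H3), \eqref{eq:thick} and Lemma~\ref{lem:small}, almost every point of $Y$ has an open neighbourhood such that, for large $n$, all the pieces of the class of $\nu_n$ meeting it have diameter at most $\delta$. Let $U$ be a finite union of these neighbourhoods with $\mu(Y\setminus U)<\gamma^2/2$. Then (i) holds.

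To check (ii), take $\hat x$ with $x\in A_0$, outside the two exceptional sets. If $\chi(\hat x)\le0$, then (N) holds. If $\chi(\hat x)>0$ and $x\in Y$, then (U) holds.

In the remaining case $\chi(\hat x)>0$ and $x\notin Y$. We claim that $h_x-s\chi(\hat x)\le\Phi(x)$. This is clear if $h_x=0$. If $h_x>0$, then the smaller exponent of $\mu_x$ is negative. So $\chi(\hat x)=\lambda_x$, and the claim follows from the definitions of $Y$ and $\Phi$. Therefore (B$_c$) holds for the $c$ with $h_x\le c<h_x+\gamma$.
\end{proof}

\section{Upper bound for the free energy}\label{sec:bound}

In this section we prove Proposition~\ref{prop:main}. The constants implicit in $O(\cdot)$ depend only on $r$, $D$ and $\kappa$.

\subsection*{Choice of constants}
Let $K$ be the largest constant in Lemma~\ref{lem:count}. Choose $q$ so large that
\[
\|Df^q\|_\infty<e^{q\lambda}\quad\text{and}\quad\log(KDq/\gamma)\le\gamma q .
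\]
Let $\eps$ be given by Lemma~\ref{lem:rep}, uniformly for the maps $f_n^q$.

Put $L_1=1/\gamma$. For $\ell=1,\dots,1/\gamma$ in turn, put $\eta_\ell=\frac14\eps e^{-L_\ell q\lambda}$. Choose $m_\ell\ge L_\ell/\gamma$ so large that Lemma~\ref{lem:blocks} applies with $\eta=\eta_\ell$ and $k=qm_\ell$. Let $G_\ell$ be the resulting open set, and put $L_{\ell+1}=m_\ell/\gamma$.

The set $G:=\bigcap_\ell G_\ell$ is open, and $\hat\mu(G)>1-2\gamma$. The function
\[
\Psi:=\Phi+D\,{\bf 1}_{\hat M\setminus G}\ge\kappa
\]
is upper semicontinuous, so for all large $n$,
\begin{equation}\label{eq:Psi}
\int\Psi\,d\hat\nu_n\le P+4D\gamma .
\end{equation}

Fix $n$ so large that \eqref{eq:thick} and \eqref{eq:Psi} hold, and that $\|Df_n^q\|_\infty\le e^{q\lambda}$ and $\|Df_n^{\pm1}\|_\infty\le e^{D-2}$. We also require, for each $\ell$, that
\begin{itemize}
\item Lemma~\ref{lem:blocks}(i) holds;
\item $d(f_n^jx,f^jx)\le\eta_\ell$ for all $x\in M$ and $0\le j\le qm_\ell$;
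\item the function $\chi_{qm_\ell}$ changes by at most $\gamma$ when $f$ is replaced by $f_n$.
\end{itemize}
Write $g=f_n^q$, $h=h(\nu_n)$ and $\lambda^+=\lambda^+(\nu_n)$. It suffices to prove that
\begin{equation}\label{eq:goal}
h\le s\lambda^++P+O(\gamma),
\end{equation}
since we may then let $n\to\infty$ and afterwards $\gamma\to0$.

By the ergodic theorem, Egorov's theorem and (H2), there is a set of positive $\nu_n$-measure, contained in a single piece $H$ of the class of $\nu_n$, on which the following two limits are uniform. First, $\frac1N\log\|Dg^N|_{E^u}\|\to q\lambda^+$. Second, the Birkhoff averages of $\Psi$ under $g$, taken along the unstable direction, converge to limits which are at most $\int\Psi\,d\hat\nu_n$.

By (H4) there is a bounded unstable arc $\sigma$, of speed at most $\eps$, such that the set $Z\subset[-1,1]$ of parameters of these points satisfies
\begin{equation}\label{eq:dim}
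\dim_H Z\ge h/\lambda^+ .
\end{equation}
We apply the construction of Section~\ref{sec:inducing} to $g$ and $\sigma$. Let $\hat x_j(u)\in\hat M$ be the tangent line to $g^j\circ\sigma$ at $u$. Note that $|\alpha_j|,|\beta_j|\le Dq$. We shall count the intervals $J_N(u)$, $u\in Z$, for large $N$.

\subsection*{Histories}
Let $u\in Z$. Its return times cut $[0,N)$ into excursions and a final stretch, which runs from the last return in $[0,N]$ to $N$ and may be empty. There are $1/\gamma$ disjoint ranges $(L_\ell,L_{\ell+1}]$. So for some $\ell$, the excursions with length in this range have total length at most $\gamma N$. Fix such an $\ell$ and put $m=m_\ell$.

We call these excursions \emph{medium}, the shorter ones \emph{short} and the longer ones \emph{long}. The final stretch is always regarded as long.

Next choose a residue class modulo $m$ such that, summing over the $j\in[0,N)$ in this class,
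\begin{equation}\label{eq:offset}
m\sum_j\Psi(\hat x_j(u))\le\sum_{j=0}^{N-1}\Psi(\hat x_j(u))\le N(P+O(\gamma)).
\end{equation}
The intervals $[j,j+m)\subset[0,N)$ with $j$ in this class are the \emph{blocks}. To each block we assign a \emph{type}. If $\hat x_j(u)\in G$, the type is one of the conditions (N), (U), (B$_c$) satisfied by $\hat x_j(u)$ at level $\ell$. Otherwise the type is (E), for exceptional.

The \emph{history} of $u$ consists of its labels and return times up to time $N$, the index $\ell$, the residue class, and the types of the blocks. By the choice of $q$, the number of histories is at most $e^{O(\gamma qN)}$.

\subsection*{Counting for a fixed history}
Fix a history which occurs in $Z$. Let $E_{long}$ be the union of the long excursions, including the final stretch. A block is \emph{free} if it does not meet $E_{long}$. A free block is \emph{active} if it has type (U) or (B$_c$), and \emph{passive} otherwise. For an active block $B$, put $c_B=c$ if the type is (B$_c$), and $c_B=0$ if it is (U).

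For each active block of type (B$_c$) we further specify a ball of $\B_c$ containing the point $g^j(\sigma(u))$ at the start of the block. The number of ways to do this is at most
\[
\exp\Big(\sum_{B\text{ active}}qm(c_B+\gamma)\Big).
\]
Once this is done, at every time $i$ in an active block the points $g^i(\sigma(u))$ are confined to a set of diameter at most $4\eta_\ell$. For type (B$_c$) this follows from the choice of $n$. For a block of type (U) starting at $j$, all the points $g^j(\sigma(u))$ lie in the piece $g^j(H)$. This piece meets $U$, so Lemma~\ref{lem:blocks}(i) applies.

We now determine the intervals $J_i(u)$ at the successive return times, and finally $J_N(u)$.
\begin{itemize}
\item For a short excursion which starts in an active block, we use Lemma~\ref{lem:count}(c). It applies by the choice of $\eta_\ell$.
\item For the other short excursions and for the medium ones, we use Lemma~\ref{lem:count}(a). Let $E$ be the union of these excursions.
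\item For a long excursion of length $k$ we use \eqref{eq:tail}. Since $k\ge1/\gamma$, that bound is at most $sS+\kappa qk+O(\gamma qk)$.
\item Suppose that the final stretch has length $k\ge\gamma N$. Along it $S\ge kq\lambda^+-o(N)$, by uniform convergence on $Z$. By \eqref{eq:thick} this exceeds $kq\lambda/r$ for large $N$, so \eqref{eq:tail} applies again. If instead $k<\gamma N$, then $|S|$ and the logarithm of the bound in Lemma~\ref{lem:count}(b) are both $O(\gamma qN)$.
\end{itemize}
Since $\log K\le\gamma q$, the number $\mathcal N$ of intervals $J_N(u)$ with the given history satisfies
\begin{equation}\label{eq:first}
\log\mathcal N\le\sum_{B\text{ active}}qmc_B+S(E)+sS(E_{long})+\kappa q\,\#E_{long}+O(\gamma qN).
\end{equation}

We convert this into a sum over blocks. There are at most $\gamma N/m+1$ long excursions. So the times which lie neither in $E_{long}$ nor in a free block number at most $2\gamma N+4m$. The medium excursions occupy at most $\gamma N$ times. The short excursions which straddle an endpoint of a block occupy at most $L_\ell(N/m+1)\le\gamma N+L_\ell$ times.

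Apart from these $O(\gamma N)$ times, $E$ coincides with the union of the passive blocks. Using $|\beta_j|\le Dq$, we obtain from \eqref{eq:first} that
\begin{align}
\log\mathcal N-sS([0,N))\le{}&\sum_{B\text{ active}}\big(qmc_B-sS(B)\big)+\sum_{B\text{ passive}}(1-s)S(B)\notag\\
&+\kappa q\,\#E_{long}+O(\gamma qN).\label{eq:second}
\end{align}

Take any $u\in Z$ with this history, and a free block $B=[j,j+m)$. The choices of $q$ and $n$ give
\[
S(B)=qm\big(\chi_{qm}(\hat x_j(u))+O(\gamma)\big).
\]
The term of $B$ in \eqref{eq:second} is therefore at most $qm(\Psi(\hat x_j(u))+O(\gamma))$. Indeed, for types (N) and (U) it is at most $O(\gamma qm)$. For type (B$_c$) it is at most $qm(\Phi+O(\gamma))$, and for type (E) it is at most $Dqm$.

The blocks which are not free cover $E_{long}$, apart from at most $2m$ times, and $\Psi\ge\kappa$ everywhere. So these blocks account for the term $\kappa q\,\#E_{long}$. By \eqref{eq:offset}, the right hand side of \eqref{eq:second} is at most $qN(P+O(\gamma))$. Finally $S([0,N))\le qN(\lambda^++O(\gamma))$, and so
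\[
\log\mathcal N\le qN\big(s\lambda^++P+O(\gamma)\big).
\]

\subsection*{Conclusion}
Summing over the histories, we see that for every large $N$ the set $Z$ is covered by at most $\exp\big(qN(s\lambda^++P+O(\gamma))\big)$ intervals $J_N(u)$, $u\in Z$. Each of them is $N$-admissible, so its length is at most
\[
2\eps/\|D(g^N\circ\sigma)(u)\|=e^{-qN(\lambda^++o(1))},
\]
uniformly on $Z$. Therefore
\[
\dim_HZ\le\frac{s\lambda^++P+O(\gamma)}{\lambda^+}.
\]
Together with \eqref{eq:dim} this gives \eqref{eq:goal}, and Proposition~\ref{prop:main} is proved. \qed

\section{Continuation of classes and of their measures}\label{sec:proofs}

The homoclinic classes and their entropies are the same for $f$ and $f^{-1}$. In the proofs of Theorems~\ref{thm:classes} and~\ref{thm:MME} we may therefore assume that $\lambda_{\min}(f)=\lambda^u(f)$. We pass to subsequences freely to make measures converge.

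\begin{proof}[Proof of Theorem~\ref{thm:classes}]
Suppose that $\nu_n$ are ergodic measures for $f_n$ with
\[
\liminf_n h(\nu_n)>\kappa>\lambda^u(f)/r .
\]
By Proposition~\ref{prop:main} with $s=0$, some class of $f$ with entropy larger than $\kappa$ is matched with $(\nu_n)_n$.

Apply this first with $f_n=f$. It shows that the $\nu_n$ cannot lie in pairwise distinct classes. We thus recover from \cite{BCS1} that $\H(f,t')$ is finite for every $t'>\lambda^u(f)/r$. Hence we can choose $\kappa\in(\lambda^u(f)/r,t)$ such that no class of $f$ has entropy in $(\kappa,t)$.

If the theorem fails, then along a subsequence there are classes in $\H(f_n,t)$ which are not continuations of classes in $\H(f,t)$. Choose measures $\nu_n$ in them with $h(\nu_n)\ge t-1/n$. Some class with entropy larger than $\kappa$, and hence at least $t$, is matched with $(\nu_n)_n$. This is a contradiction.
\end{proof}

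\begin{proof}[Proof of Theorem~\ref{thm:SRB}]
Let $\nu_n\to\mu$ be SRB measures for $f_n$ with $\liminf_n h(\nu_n)\ge b$, and let $a\in(\lambda^u(f)/r,b)$. We have $h(\nu_n)-s\lambda^+(\nu_n)=(1-s)h(\nu_n)$. Apply Proposition~\ref{prop:main} with $\kappa=(1-s)a$ and divide by $1-s$. This gives
\[
b-a\le\int_X\Big(\lambda_x-a-\frac{\lambda_x-h_x}{1-s}\Big)^+d\mu(x).
\]
Since $h_x\le\lambda_x$ on $X$, the integrand decreases as $s\to1$. It tends to zero wherever $h_x<\lambda_x$. Therefore
\begin{equation}\label{eq:SRB}
b-a\le\int_{X\cap\{h_x=\lambda_x\}}(h_x-a)^+\,d\mu(x).
\end{equation}

By (H6) and Theorem~\ref{thm:classes}, $f$ has finitely many SRB measures with entropy above any level larger than $\lambda^u(f)/r$. So we may choose $a$ such that none has entropy in $(a,b)$. Then \eqref{eq:SRB} shows that some matched class contains an SRB measure with entropy at least $b$. Arguing by contradiction as in the previous proof, we obtain the first statement of (a). By (H6) each continuation contains at most one SRB measure of $f_n$, which gives $N(f_n,b)\le N(f,b)$.

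Under the hypothesis of (b), the integrand in \eqref{eq:SRB} is at most $b-a$. Hence $h_x=\lambda_x=b$ for $\mu$-almost every $x$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MME}]
Let $\C_n$ be classes of $f_n$, and let $\nu_n\in\C_n$. Suppose that $\nu_n\to\mu$, and that $h(\nu_n)$ and $h(\C_n)$ both converge to some $t>\lambda^u(f)/r$. By (H1), every matched class has entropy at most $t$. For $\kappa\in(\lambda^u(f)/r,t)$, Proposition~\ref{prop:main} with $s=0$ gives
\[
t-\kappa\le\int_X(h_x-\kappa)^+\,d\mu\le(t-\kappa)\,\mu(X).
\]
Hence almost every ergodic component of $\mu$ has entropy $t$ and lies in a matched class, and this class has entropy $t$.

Take first $f_n=f$ and $\C_n=\C$, with $h(\nu_n)\to h(\C)$. The only matched class is $\C$. So $\C$ contains a measure with entropy $h(\C)$, and it is unique by (H6).

For general $f_n\to f$, take $\C_n=\C_{f_n}$. By (H1), $\liminf_n h(\C_n)\ge h(\C)$. Hence $h(\C_n)>\lambda^u(f_n)/r$ for large $n$, and $\nu_n:=\mu_{\C_n}$ exists. Consider any subsequence along which $h(\C_n)\to t$ and $\nu_n\to\mu$. Then $t\ge h(\C)$, and by hypothesis $\C$ is the only matched class with entropy at least $h(\C)$. Therefore $t=h(\C)$ and $\mu=\mu_\C$. It follows that the whole sequences converge.
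\end{proof}

\begin{remark}\label{rmk:sharp}
The conjecture on SRB measures in \cite{BLY} speaks of entropy ``larger than $b$''. This has to be read as ``at least $b$''. Indeed, take a path of Anosov diffeomorphisms which ends at a linear one, and starts at a map whose SRB measure does not have maximal entropy. Along this path the entropy of the SRB measure is continuous. Let $b$ lie strictly between its initial and final values. At the last parameter where the entropy equals $b$, the strict count jumps from zero to one. The strict version does follow from Theorem~\ref{thm:SRB} whenever $b$ is not the entropy of an SRB measure of $f$.

Together, Theorems~\ref{thm:classes} and~\ref{thm:MME} produce a measure of maximal entropy whenever $h_{top}(f)>\lambda_{\min}(f)/r$. Buzzi's examples \cite{Buz} have no such measure, while $h_{top}(f)/\lambda^u(f)$ is arbitrarily close to $1/r$. So the factor $1/r$ cannot be lowered in both theorems.
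\end{remark}

\begin{thebibliography}{BCS3}

\bibitem[Bro]{Bro} A. Brown, \emph{Smoothness of stable holonomies inside center-stable manifolds}, Ergodic Theory Dynam. Systems \textbf{42} (2022), 3593--3618.

\bibitem[Bur1]{Bur} D. Burguet, \emph{Maximal measure and entropic continuity of Lyapunov exponents for $C^r$ surface diffeomorphisms with large entropy}, Ann. Henri Poincar\'e \textbf{25} (2024), 1485--1510.

\bibitem[Bur2]{BurSRB} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. \textbf{235} (2024), 1019--1062.

\bibitem[Buz]{Buz} J. Buzzi, \emph{$C^r$ surface diffeomorphisms with no maximal entropy measure}, Ergodic Theory Dynam. Systems \textbf{34} (2014), 1770--1793.

\bibitem[BCS1]{BCS1} J. Buzzi, S. Crovisier, O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. (2) \textbf{195} (2022), 421--508.

\bibitem[BCS2]{BCS2} J. Buzzi, S. Crovisier, O. Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. \textbf{230} (2022), 767--849.

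\bibitem[BCS3]{BCS3} J. Buzzi, S. Crovisier, O. Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv:2501.07455.

\bibitem[BLY]{BLY} J. Buzzi, C. Luo, D. Yang, \emph{Continuity properties of ergodic measures of maximal entropy for $C^r$ surface diffeomorphisms}, arXiv:2412.19658.

\bibitem[DT]{DT} N. Dobbs, M. Todd, \emph{Free energy and equilibrium states for families of interval maps}, Mem. Amer. Math. Soc. \textbf{286} (2023), no. 1417.

\bibitem[FT]{FT} J. M. Freitas, M. Todd, \emph{Statistical stability of equilibrium states for interval maps}, Nonlinearity \textbf{22} (2009), 259--281.

\bibitem[Kat]{Kat} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980), 137--173.

\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms I, II}, Ann. of Math. (2) \textbf{122} (1985), 509--539, 540--574.

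\bibitem[LuY]{LuY} C. Luo, D. Yang, \emph{Upper semi-continuity of metric entropy for $C^{1,\alpha}$ diffeomorphisms}, arXiv:2504.07746.

\bibitem[RRTU]{RRTU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi, R. Ures, \emph{Uniqueness of SRB measures for transitive diffeomorphisms on surfaces}, Comm. Math. Phys. \textbf{306} (2011), 35--49.

\end{thebibliography}

\end{document}
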